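\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\OO{\mathcal O}
\newcommand\hF{\mathrm h_{\mathcal F}}
\newcommand\eps{\varepsilon}
\newcommand\adeg{\widehat{\deg}\,}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\gl{\mathfrak l}

\title{Rational points on $X_0^+(N)$ in composite level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every composite $N\neq 65,91,125$ such that $X_0^+(N)$ has positive genus, the rational points of $X_0^+(N)$ are cusps or CM points. None of these restrictions on a composite level can be removed. This extends the theorem of Bilu, Parent and Rebolledo from prime powers to all composite levels. The main new tool is an isogeny bound with leading constant $10$, which is small enough to make a computer sieve unnecessary. The case of prime level remains open.

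\medskip
AMS 2020 Mathematics Subject Classification 11G18 (primary), 11G05, 11G16, 14G40 (secondary).
\end{abstract}

\section{Introduction}

Let $N>1$ be an integer, $X_0(N)$ the modular curve classifying elliptic curves with a cyclic subgroup of order $N$, and $X_0^+(N)$ its quotient by the Fricke involution $w_N$. A rational point of $X_0^+(N)$ is called \emph{trivial} if it is a cusp or a CM point. Elkies \cite{El04} conjectured that there are no others when $N$ is large.

Building on \cite{BP11}, Bilu, Parent and Rebolledo \cite{BPR13} proved that $X_0^+(p^r)(\Q)$ is trivial for $r>1$ and all primes $p\ge11$, $p\ne13$. Together with the results on small primes recalled in their introduction, and the quadratic Chabauty computations in levels $169$ \cite{BDMTV19} and $125$ \cite{AM22}, this settles the proper prime powers.

The extension to levels with several prime factors is proposed in \cite{BPR13}. Momose \cite{Mo87}, completed by Arai and Momose \cite{AM10}, treated the composite multiples of a prime $p\ge11$, $p\neq13$, when $J_0^-(p)(\Q)$ is finite. This hypothesis can fail, for instance at $p=389$. The composite levels of genus $2$ to $6$ are also known \cite{Ga02,AM22}. For non-squarefree $N$, Hashimoto, Keller and Le Fourn \cite{HKL25} recently proved integrality results, up to denominators at $2$ and $61$, on the full Atkin--Lehner quotient. The first aim of this article is to settle every composite level.

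\begin{theorem}\label{MT}
Let $N$ be a composite integer such that $X_0^+(N)$ has positive genus. If $N\notin\{65,91,125\}$, then all points of $X_0^+(N)(\Q)$ are trivial.
\end{theorem}

Each of the remaining composite levels does carry non-trivial points:
\begin{itemize}
\item $X_0^+(N)\simeq\mathbb P^1$ for
\begin{equation}\label{genus0}
N=4,6,8,9,10,12,14,15,16,18,20,21,24,25,26,27,32,35,36,39,49,50;
\end{equation}
\item $X_0^+(65)$ is an elliptic curve of rank one;
\item $X_0^+(91)$ has exactly two non-trivial rational points and $X_0^+(125)$ exactly one \cite{Ga02,BBBM21,AM22}.
\end{itemize}

We keep the three steps of \cite{BP11,BPR13}: integrality, an upper bound for the height of integral points, and a lower bound coming from isogenies. A modular unit rules out integral points over real quadratic fields altogether. Over imaginary fields we obtain, for the Faltings height of the underlying curve,
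$$
\frac1{10}N^{1/2}-O(\log N)\le \hF(E)\le\frac\pi6N^{1/4}+O(\log N).
$$
Everything then depends on the constant on the left. With the isogeny theorem of Gaudron and R\'emond \cite{GR14}, one would be left with all levels up to more than $10^{13}$, and the sieve of \cite{BPR13} is designed for prime powers. Our second aim is therefore a much sharper isogeny bound.

\begin{theorem}\label{tiso}
Let $E$ be a non-CM elliptic curve over a number field $K$, with a $K$-rational cyclic subgroup $C$ of order $N$. Put $\delta=[K:\Q]$ if $K$ is totally real and $\delta=[K:\Q]/2$ otherwise, and put $h=\max_{d\mid N}\hF(E/C[d])$. Then
\begin{equation}\label{eiso}
\sqrt N\le\delta\,(10h+6\log N+15).
\end{equation}
\end{theorem}

Note that $h\le\hF(E)+\frac12\log N$. The constant corresponding to our $10$ is $10^{3.5}$ in \cite[Theorem~1.4]{GR14}. In the refinements of Furio and Lombardo \cite{FL23} and Furio \cite[Theorem~5.1]{Fu24} it is $1454$, or $1266.4$ under an extra assumption. Theorem~\ref{tiso} leaves only $N<2^{14}$, and this range is covered by the modular unit and Momose's results. We quote published data on a few newforms of level at most $91$, but need no new machine computation.

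Here are two consequences for elliptic curves. A \emph{quadratic $\Q$-curve of degree $N>1$} is a non-CM elliptic curve over a quadratic field which is linked to its conjugate by a cyclic $N$-isogeny over $\bar\Q$.

\begin{corollary}\label{c1}
If the degree of a quadratic $\Q$-curve is composite, then it is $65$, $91$, $125$, or one of the numbers \eqref{genus0}.
\end{corollary}

\begin{corollary}\label{c2}
If the degree of a quadratic $\Q$-curve is not a prime power, then its $j$-invariant is not an algebraic integer.
\end{corollary}

We do not prove triviality for prime $N$; see Remark~\ref{rprime}.

\paragraph{Plan of the article}
Section~\ref{Units} deals with integral points. In Section~\ref{Isogeny} we prove Theorem~\ref{tiso} and bound the level. In Section~\ref{Mazur} we prove integrality and conclude.

\paragraph{Convention}
We write $\eta$ for the Dedekind function and $\Delta=\eta^{24}$. The stable Faltings height $\hF$ is taken in its original normalization, $\|\alpha\|^2=\frac i2\int\alpha\wedge\bar\alpha$. Given $(E,C)\in Y_0(N)$ and $d\mid N$, we put $E_d=E/C[d]$. If $E$ has no CM, the cyclic isogeny $E\to E_d$ generates $\mathrm{Hom}(E,E_d)$, so every isogeny $E\to E_d$ has degree at least $d$.

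\section{Modular units and integral points}\label{Units}

By an \emph{exceptional point of level $N$} we mean a non-CM point $x=(E,C)\in Y_0(N)(K)$ with $x^\sigma=w_Nx$, where $K$ is a quadratic field with non-trivial automorphism $\sigma$. We take $E$ and $C$ defined over $K$, and call $x$ \emph{integral} if $j(E)\in\OO_K$. Quadratic $\Q$-curves of degree $N$ give exceptional points of level $N$. In this section we prove two statements.

\begin{theorem}\label{tup}
Let $K$ be imaginary quadratic, $(E,C)\in Y_0(N)(K)$ with $j(E)\in\OO_K$, and $p$ a prime factor of $N$. Then for all $d\mid N$
$$
\hF(E_d)\le\frac\pi6\sqrt p+\frac14\log p-1.8.
$$
\end{theorem}

\begin{theorem}\label{tunit}
Assume that $N$ is not a prime power and that there is an integral exceptional point of level $N$ over $K$. Then $K$ is imaginary, $N$ is prime to $30$, and the exponents of $7$ and $13$ in $N$ are even.
\end{theorem}

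\subsection{Heights: proof of Theorem~\ref{tup}}

Let $E=\C/\Lambda$, with $\Lambda$ homothetic to $\Z+\tau\Z$. Let $y(E)$ be the covolume of $\Lambda$ divided by the squared length of a shortest non-zero vector. It equals $\mathrm{Im}\,\tau$ when $\tau$ is reduced, so $y(E)\ge\sqrt3/2$. Put
$$
\psi(E)=-\log\bigl(2\pi|\eta(\tau)|^2(\mathrm{Im}\,\tau)^{1/2}\bigr),\qquad
\psi_0(y)=\frac\pi6y-\frac12\log y-\log2\pi .
$$
The product formula for $\eta$, with $|q|\le e^{-\pi\sqrt3}$, gives
\begin{equation}\label{epsi}
|\psi(E)-\psi_0(y(E))|<0.01,\qquad\text{and hence}\qquad\psi(E)>-1.33.
\end{equation}
For $E$ over a number field $K$ we have \cite[Proposition~1.1]{Si86}
\begin{equation}\label{eh}
\hF(E)\ge\frac1{[K:\Q]}\sum_{\iota:K\to\C}\psi(E^\iota),\qquad\text{with equality if } j(E)\in\OO_K.
\end{equation}
Finally, an isogeny of degree $d$ changes $\hF$ by at most $\frac12\log d$ \cite[Lemma~5]{Fa83}.

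\begin{proof}[Proof of Theorem~\ref{tup}]
The curve $E_d$ is $p$-isogenous over $K$ to a curve $E'$, namely $E_{dp}$ or $E_{d/p}$. For both curves $\hF=\psi$, by \eqref{eh}. Let $y_0\le y_1$ be the numbers $y(E_d)$ and $y(E')$. We claim that $y_0\le\sqrt p$.

Represent the two curves by lattices $\Lambda'\subset\Lambda$ of index $p$, with shortest vectors $w'$ and $w$. If these are linearly independent over $\R$, then $|w||w'|$ is at least the covolume of $\Lambda$, which means $y_0y_1\le p$. Otherwise $w'=\pm w$ or $\pm pw$, so $y_1=py_0$. Then \eqref{epsi} gives
$$
\frac\pi6(p-1)y_0-\frac12\log p\le\frac12\log p+0.02,
$$
whence $y_0<\sqrt2$. This proves the claim. The maximum of $\psi_0$ on $[\sqrt3/2,\sqrt p]$ is attained at $\sqrt p$, so $\hF(E_d)\le\psi_0(\sqrt p)+0.01+\frac12\log p$.
\end{proof}

\subsection{Real lattices}

Let $\Lambda$ be stable under complex conjugation. Write $\Lambda\cap\R=\Z\omega^+$ and $\Lambda\cap i\R=\Z i\omega^-$ with $\omega^\pm>0$. Put $s=\log(\omega^-/\omega^+)$, and let $\nu\in\{1,2\}$ be the index of $\Z\omega^++\Z i\omega^-$ in $\Lambda$. The discriminant $\Delta(\Lambda)$ is positive if $\nu=1$ and negative if $\nu=2$. The index $\nu$ does not change on passing to a stable sublattice of odd index.

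We may take $\tau=ie^s$ if $\nu=1$ and $\tau=(1+ie^s)/2$ if $\nu=2$. So $12\psi(\C/\Lambda)=F_\nu(s)$ for a smooth function $F_\nu$. Replacing $\Lambda$ by $i\Lambda$ shows that $F_\nu$ is even.

\begin{lemma}\label{lconv}
For $c\ge\log5$, the function $s\mapsto F_\nu(s+c)-F_\nu(s)$ is strictly increasing.
\end{lemma}

\begin{proof}
Put $G=F_\nu'$ and $u=2\pi e^s/\nu$. Then $G$ is odd, and
$$
G(s)=uP-6,\qquad P=1-24\sum_{n\ge1}\frac{nq^n}{1-q^n},\qquad q=(-1)^{\nu-1}e^{-u}.
$$
If $\nu=1$, then $P$ is positive and increasing for $s\ge0$, so $G$ is strictly increasing on $\R$.

Let $\nu=2$. For $s\ge0$ we have $u\ge\pi$, and the alternating series gives $1+20e^{-u}\le P\le1+24e^{-u}$. Hence
$$
u-6<G(s)<u-2,\qquad G(s)\ge u+20\pi e^{-u}-6\ge\log(20\pi)-5>-1.
$$
We must show that $G(s')>G(s)$ when $s'-s\ge\log5$. As $G$ is odd, we may assume $s'\ge|s|$. If $s\ge0$, then $G(s')>5u-6>u-2>G(s)$. If $s<0$, then $G(s')>\pi\sqrt5-6>1>G(s)$.
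\end{proof}

\subsection{A modular unit: proof of Theorem~\ref{tunit}}

If $N=n^2N'$ with $N'>1$, the isogeny $E_n\to E_{nN'}$ is an integral exceptional point of level $N'$ over $K$. So we may assume that every prime factor of $N$ has exponent $1$ or $2$, without changing the primes or the parities of their exponents.

Let $m>1$ be a prime power with $N=mm'$ and $\gcd(m,m')=1$. Then $m'>1$. Consider the function
$$
U(z)=\frac{\Delta(z)\Delta(Nz)}{\Delta(mz)\Delta(m'z)}
$$
on $X_0(N)$. It is defined over $\Q$ and invariant under $w_N$, so $U(x)\in\Q$. Both $\Delta(z)/\Delta(mz)$ and $m^{12}\Delta(mz)/\Delta(z)$ are integral over $\Z[j]$ \cite[Chapter~12, \S2]{La87}. Hence $U(x)$ is a unit away from $m$. By symmetry it is a unit away from $m'$. Therefore
\begin{equation}\label{eunit}
U(x)=\pm1 .
\end{equation}
Write $E_d=\C/\Lambda_d$, where $\Lambda_d\supset\Lambda_1$ has index $d$. Then $U(x)=\Delta(\Lambda_1)\Delta(\Lambda_N)/\bigl(\Delta(\Lambda_m)\Delta(\Lambda_{m'})\bigr)$. If $K$ is real, we choose these lattices stable under conjugation.

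Suppose first that $m\in\{2,3,4,5,7,9,13,25\}$. The function $t=(\eta(z)/\eta(mz))^{24/(m-1)}$ is a $\Q$-isomorphism $X_0(m)\to\mathbb P^1$, and $t\circ w_m=m^{12/(m-1)}/t$. Following Momose, we compare the points $x_1=(E_1\to E_m)$ and $x_2=(E_{m'}\to E_N)$ of $X_0(m)$. They satisfy $x_1^\sigma=w_mx_2$, so
$$
V:=t(x_1)/t(x_2)=m^{-12/(m-1)}\,\mathrm N_{K/\Q}\bigl(t(x_1)\bigr)
$$
is rational. Since $V^{m-1}=U(x)$, we have $V=\pm1$. Since $E_1\not\simeq E_{m'}$, we have $V=-1$. This is impossible if $K$ is imaginary, because norms are then positive. It is also impossible if $K$ is real and $m\in\{2,4\}$. Indeed $m'$ is then odd, so $\Delta(\Lambda_1)\Delta(\Lambda_{m'})$ and $\Delta(\Lambda_m)\Delta(\Lambda_N)$ are positive, whereas $U(x)=V^{m-1}=-1$.

It remains to exclude the case where $K$ is real and $N$ is odd. We can then choose $m\ge5$. All the $\Lambda_d$ have the same index $\nu$. The eigenspaces of conjugation on the cyclic group $\Lambda_N/\Lambda_1$ have coprime orders $N^+$ and $N^-$, with $N^+N^-=N$. The parameter of $\Lambda_d$ is
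$$
s_d=s_1+\log\gcd(d,N^+)-\log\gcd(d,N^-).
$$
Thus $s_m-s_1=s_N-s_{m'}=\pm\log m$ and $s_{m'}\ne s_1$. But \eqref{eunit} gives $F_\nu(s_m)-F_\nu(s_1)=F_\nu(s_N)-F_\nu(s_{m'})$, contradicting Lemma~\ref{lconv}. \qed

\section{An upper bound for the level}\label{Isogeny}

The purpose of this section is to prove Theorem~\ref{tiso}, which we shall use through the following consequence.

\begin{theorem}\label{tlevel}
Let $E$ be a non-CM elliptic curve over an imaginary quadratic field $K$, with $j(E)\in\OO_K$ and with a $K$-rational cyclic subgroup of composite order $N$. Then $N<2^{14}$. If $7\mid N$, then $N<5000$.
\end{theorem}

\begin{proof}
For each prime $p\mid N$, Theorems~\ref{tiso} and~\ref{tup} give
$$
\sqrt N\le5.24\sqrt p+2.5\log p+6\log N-3 .
$$
Taking $p\le\sqrt N$, we get $\sqrt N\le5.24N^{1/4}+7.25\log N-3$, which fails for $N\ge2^{14}$. Taking $p=7$, we get $\sqrt N\le6\log N+15.8$, which fails for $N\ge5000$.
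\end{proof}

Like the proofs of Masser--W\"ustholz \cite{MW90} and Gaudron--R\'emond \cite{GR14}, our proof of Theorem~\ref{tiso} exploits a short period. As in \cite{GR14}, the framework is Bost's slope method \cite{Bo96}. The saving comes from choosing the polarization of $E\times E_N$ in the whole ample cone, and from replacing the zero lemma by a nearly optimal Seshadri bound. We use all sections at once, filtered by their order of vanishing, in the spirit of \cite{FW94}.

Fix an archimedean place $v_0$ of $K$, complex if possible, and use it to view $K$ inside $\C$. In any finite extension of $K$, the proportion of embeddings above $v_0$ is $1/\delta$. Put
$$
\eps=\sqrt7/2,\qquad\mu=h+\tfrac12\log N .
$$
The right side of \eqref{eiso} is $\delta\bigl(10(h+1.33)+6\log N+1.7\bigr)$, and $h+1.33>0$. So we may assume $N\ge1000$, and then $\mu>0$. If $y=y(E_d)\ge\sqrt N/\eps$ for some $d$, then $y>23$, and \eqref{epsi} and \eqref{eh} give
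$$
\delta(h+1.33)\ge\psi_0(y)+1.32\ge0.4y\ge0.3\sqrt N,
$$
which implies \eqref{eiso}. We therefore assume that
\begin{equation}\label{ethick}
y(E_d)<\sqrt N/\eps\qquad\text{for all } d\mid N.
\end{equation}

\subsection{A polarization with a short period}

Put $A=E_1\times E_N$. Choose $\tau=\tau_1+i\tau_2$ such that $E_d(\C)=\C/\Gamma_d$ with $\Gamma_d=\Z+d\tau\Z$. As $E$ has no CM, the homomorphisms between the $E_d$ are defined over $K$ and are multiplications by rational numbers. So every elliptic curve $B\subset A$ through the origin has tangent line $\C(m,m')$, with $m,m'$ coprime integers. Put $d=\gcd(m',N)$. Then
$$
\{z: mz\in\Gamma_1,\ m'z\in\Gamma_N\}=\Gamma_{N/d},\qquad m'\Gamma_1+m\Gamma_N=\Gamma_d .
$$
Hence $B\simeq E_{N/d}$, and the map $\kappa(u,u')=m'u-mu'$ identifies $A/B$ with $E_d$.

\begin{proposition}\label{ppol}
There are an ample class $L\in\mathrm{NS}(A)\otimes\Q$ with $L^2=2$ and Riemann form $H$, and a period $\omega$ of $A(\C)$, such that:
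\begin{enumerate}
\item[(i)] $L\cdot B\ge\eps$ for every elliptic curve $B\subset A$, and $L\cdot B_0\le N$ for one such curve $B_0$;
\item[(ii)] $Y:=1/H(\omega,\omega)$ is as close as we wish to $\sqrt N/2$;
\item[(iii)] for $n$ sufficiently divisible, $nL$ is the class of a symmetric line bundle $L_n$ defined over $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Pull back the origin of $E_1$ by the three maps $(u,u')\mapsto u,\ u',\ u+u'$. We get symmetric divisors over $K$, with Riemann forms $|u|^2/\tau_2$, $|u'|^2/\tau_2$ and $|u+u'|^2/\tau_2$. Let $W$ be their $\Q$-span. Then $W\otimes\R$ contains the positive form
$$
H_0=\frac{|u-\tau_1u'|^2+\tau_2^2|u'|^2}{\tau_2^2\sqrt N}.
$$
Its determinant is the inverse of the covolume $N\tau_2^2$ of $\Gamma_1\times\Gamma_N$, so its self-intersection is $2$. Its value at the period $\omega=(\tau,1)$ is $2/\sqrt N$. Its degree on the curve $B$ above is
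$$
\frac{|m-m'\tau|^2}{\tau_2^2\sqrt N}\cdot\frac{N\tau_2}d=\sqrt N\,\frac{|m-m'\tau|^2}{d\tau_2}\ge\frac{\sqrt N}{y(E_d)},
$$
because $m-m'\tau\in\Gamma_d$. By \eqref{ethick}, the infimum of these degrees exceeds $\eps$. If $m-m'\tau$ is a shortest vector of $\Gamma_1$, the degree is at most $\sqrt N/y(E_1)<N$.

The quadric $L^2=2$ in $W$ contains the product polarization, so its rational points are dense in its real points. Thus for any $\theta>0$ it contains a rational $H$ with $(1-\theta)H_0\le H\le(1+\theta)H_0$. For small $\theta$ this $H$ has the required properties.
\end{proof}

We have $h^0(L_n)=n^2$. The next lemma is the Seshadri bound of Bauer and Szemberg \cite[Appendix]{Ba98}; we include the short argument.

\begin{lemma}\label{ljets}
A non-zero section of $L_n$ vanishes to order at most $2n/\eps$ at the origin. If $t\le\eps n-2$, every jet of order $t$ at the origin comes from a section of $L_n$.
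\end{lemma}

\begin{proof}
Let $Z\subset A$ be an irreducible curve of multiplicity $m\ge1$ at the origin. If $Z$ is elliptic, then $m=1$ and $L\cdot Z\ge\eps$. Otherwise its geometric genus is at least $2$, so adjunction gives $Z^2\ge m(m-1)+2\ge\frac78m^2$. The Hodge index theorem then gives $L\cdot Z\ge\eps m$.

Thus $L-\eps\mathcal E$ is nef on the blow-up of the origin, where $\mathcal E$ is the exceptional curve. A section of order $t$ makes $nL-t\mathcal E$ effective, whence $2n-\eps t\ge0$. If $t+2\le\eps n$, then $nL-(t+2)\mathcal E$ is nef and big. The canonical class is $\mathcal E$, so the Kawamata--Viehweg theorem gives $H^1(A,L_n\otimes\mathfrak m_0^{t+1})=0$.
\end{proof}

\subsection{Arithmetic estimates}

We write $\adeg$ for the Arakelov degree divided by the degree of the ground field. Implied constants may depend on $(A,L)$, but not on $n$.

We use the following result of Moret-Bailly and Bost \cite[\S4.3]{Bo96}. Over some finite extension $F/K$, the pair $(A,L_n)$ has a model $(\mathcal A,\mathcal L)$ with these properties. The scheme $\mathcal A$ is a smooth semistable group scheme over $\OO_F$. The hermitian line bundle $\mathcal L$ has translation-invariant curvature and is trivial along the zero section. The module $\mathcal V=H^0(\mathcal A,\mathcal L)$, with the $L^2$-norms for the Haar probability measures, is a hermitian vector bundle of slope $-\frac12\hF(A)+\frac14\log h^0(L_n)+O(1)$. In particular
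\begin{equation}\label{ebost}
\adeg\mathcal V=O(n^2\log n).
\end{equation}
Let $\Omega$ be the cotangent bundle of $\mathcal A$ along the zero section, with the metrics dual to the Riemann forms of $L$.

\begin{lemma}\label{lomega}
There is a saturated line subbundle $\Omega'\subset\Omega$ with $\adeg\Omega'\le\mu$ and $\adeg(\Omega/\Omega')\le\mu$.
\end{lemma}

\begin{proof}
The Hodge bundle $\Omega_B$ of an elliptic curve $B$, with the metrics dual to Riemann forms of degree $D$, has degree $\hF(B)+\frac12\log D$. Let $m,m',d,\kappa$ be attached to $B_0$ as above, and put $D=L\cdot B_0\in[1,N]$. Let $\Omega'$ be the kernel of $\Omega\to\Omega_{B_0}$. Then $\Omega/\Omega'$ embeds isometrically in $\Omega_{B_0}$, so its degree is at most $\hF(E_{N/d})+\frac12\log D\le\mu$.

Since $L^2=2$, the quotient Riemann form on $A/B_0=E_d$ has degree $1/D$. So the submodule $\kappa^*\Omega_{E_d}\subset\Omega'$ has degree $\hF(E_d)-\frac12\log D\le h$. Put $e=\gcd(m',N/d)$. It divides both $d$ and $N/d$, so $e\le\sqrt N$. For suitable integers $\alpha,\beta$, the homomorphism $E_d\to A$, $z\mapsto(\alpha z,\beta Nz/d)$, composed with $\kappa$, is multiplication by $e$. Pulling back by it shows that $e\Omega'\subset\kappa^*\Omega_{E_d}$. Hence $\adeg\Omega'\le h+\log e\le\mu$.
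\end{proof}

Give $\Sym^t\Omega$ the quotient metric of $\Omega^{\otimes t}$. In any orthonormal coordinates $z_1,z_2$, the monomials $z_1^az_2^{t-a}$ are orthogonal, of norm $\binom ta^{-1/2}$. By Lemma~\ref{lomega}, the filtration of $\Sym^t\Omega$ by powers of $\Omega'$ has rank one graded pieces of degrees at most
\begin{equation}\label{esym}
t\mu+\frac12\log\binom ta\qquad(0\le a\le t).
\end{equation}
Intersecting with this filtration, we see that a submodule of rank $r$ has degree at most $rt(\mu+\frac12\log2)$.

\subsection{Analytic estimates}

At each embedding of $F$, choose coordinates $z_1,z_2$ on the tangent space of $A$ which are orthonormal for the Riemann form of $L$. Above $v_0$, choose them so that $(\rho,0)$ is a period, where $\rho=Y^{-1/2}$. Let $\mathcal V_t\subset\mathcal V$ consist of the sections vanishing to order at least $t$ at the origin. For $a+b=t$, let $c_{a,b}$ be the linear form on $\mathcal V_t\otimes\C$ giving the coefficient of $z_1^az_2^b$. Put $\gamma(0)=0$ and
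$$
\gamma(\alpha)=\frac\alpha2\Bigl(1+\log\frac{\pi}\alpha\Bigr),\qquad
\gamma^*(\alpha)=-\frac\pi4Y\alpha^2+\alpha\log(2\pi\sqrt Y)+\frac1{\pi Y}.
$$

\begin{lemma}\label{lan}
At every embedding,
$$
\log\|c_{a,b}\|\le n\gamma(a/n)+n\gamma(b/n)+O(\log n).
$$
Above $v_0$, the same holds with $\gamma^*(a/n)$ in place of $\gamma(a/n)$.
\end{lemma}

\begin{proof}
A section of $L^2$-norm $1$ has sup-norm at most $S=O(n)$, by the mean value inequality on balls of radius $n^{-1/2}$. It is therefore given by a canonical theta function with $|\vartheta(z)|\le S\exp(\pi n|z|^2/2)$. Cauchy's inequality with radii $\sqrt{a/(\pi n)}$ and $\sqrt{b/(\pi n)}$ gives the first bound. It also gives the second when $a=0$.

Now work above $v_0$, with $a\ge1$ and a section in $\mathcal V_t\otimes\C$. The function $\phi=\vartheta\exp(-\pi nz_1^2/2)$ has the same leading form as $\vartheta$. Under translation by $(\rho,0)$ it is multiplied by a constant of modulus $1$. Write $\phi=\sum_b\phi_b(z_1)z_2^b$. Cauchy's inequality in $z_2$ gives
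$$
|\phi_b(z_1)|\le S\exp\bigl(n\gamma(b/n)+\pi n(\mathrm{Im}\,z_1)^2\bigr).
$$
As $\phi_b=c_{a,b}z_1^a+\cdots$, the function $\phi_b(z_1)/\sin^a(\pi z_1/\rho)$ is entire, and its modulus has period $\rho$. The maximum principle on the strip $|\mathrm{Im}\,z_1|\le R$ yields
$$
|c_{a,b}|\,(\rho/\pi)^a\le S\exp\bigl(n\gamma(b/n)+\pi nR^2\bigr)\sinh(\pi R/\rho)^{-a}.
$$
Put $\alpha=a/n$ and take $R=\alpha/(2\rho)$. Then $\pi R^2=\pi Y\alpha^2/4$, and
$$
\log\sinh(\pi R/\rho)=\frac{\pi Y\alpha}2-\log2+\log(1-e^{-\pi Y\alpha})\ge\frac{\pi Y\alpha}2-\log2-\frac1{\pi Y\alpha}.
$$
The second bound follows.
\end{proof}

\subsection{Proof of Theorem~\ref{tiso}}

Give $\mathcal G_t=\mathcal V_t/\mathcal V_{t+1}$ the quotient metrics, and let $r_t$ be its rank. Then $\adeg\mathcal V=\sum_t\adeg\mathcal G_t$. Since $\mathcal A$ is smooth, taking the leading form defines an injection of $\OO_F$-modules $\varphi_t:\mathcal G_t\to\Sym^t\Omega$. We have
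$$
\adeg\mathcal G_t=\adeg\varphi_t(\mathcal G_t)+\frac1{[F:\Q]}\sum_{\iota:F\to\C}\log\|{\textstyle\bigwedge^{r_t}}\varphi_t\|_\iota .
$$

If $t\le\eps n-2$, then $r_t=t+1$ by Lemma~\ref{ljets}. In orthonormal bases, the rows of $\varphi_t$ are the linear forms $\binom ta^{-1/2}c_{a,b}$. Apply Hadamard's inequality and \eqref{esym}. The binomial coefficients cancel, and Lemma~\ref{lan} gives
$$
\adeg\mathcal G_t\le\sum_{a+b=t}\Bigl(t\mu+n\gamma(a/n)+n\gamma(b/n)+\frac n\delta(\gamma^*-\gamma)(a/n)+O(\log n)\Bigr).
$$

The other $\mathcal G_t$ have total rank $n^2-\eps^2n^2/2+O(n)=n^2/8+O(n)$, and vanish for $t>2n/\eps$. As $\gamma$ is concave and increasing on $[0,\pi]$, Lemma~\ref{lan} gives $\log\|\varphi_t\|_\iota\le2n\gamma(1/\eps)+O(\log n)$. Since $(\log2)/\eps+2\gamma(1/\eps)<2.36$, these terms satisfy
$$
\adeg\mathcal G_t\le r_t\bigl(2n\mu/\eps+2.36\,n+O(\log n)\bigr).
$$

Sum over $t$, divide by $n^3$, and let $n\to\infty$. By \eqref{ebost},
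$$
0\le\Bigl(\frac{\eps^3}3+\frac1{4\eps}\Bigr)\mu+\frac{2.36}8+2J+\frac{J^*-J}\delta ,
$$
where $J$ and $J^*$ are the integrals of $\gamma(\alpha)$ and $\gamma^*(\alpha)$ over the triangle $\alpha,\beta\ge0$, $\alpha+\beta\le\eps$. The coefficient of $\mu$ is $0.9606\ldots<1$, and
$$
J=\frac{\eps^3}{12}\Bigl(\log\frac\pi\eps+\frac{11}6\Bigr)=0.5205\ldots,\qquad
J^*=-\frac{\pi\eps^4}{48}Y+\frac{\eps^3}6\log(2\pi\sqrt Y)+\frac{\eps^2}{2\pi Y}.
$$
Now let $Y\to\sqrt N/2$. We have $\pi\eps^4/96=0.1002\ldots$ and $\eps^3/6=0.3858\ldots$. As $N\ge1000$, in the limit $J^*\le-0.1\sqrt N+0.1\log N+0.6$. Hence
$$
0.1\sqrt N\le\delta(\mu+1.34)+0.1\log N+0.08,
$$
which implies \eqref{eiso}. \qed

\section{Mazur's method and integrality}\label{Mazur}

The last ingredient is the following.

\begin{theorem}\label{tint}
Let $N$ be as in Theorem~\ref{MT}, and not a prime power. Then every exceptional point of level $N$ is integral.
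\end{theorem}

We use Mazur's method \cite{Ma78} with the two degeneracy maps, as in \cite{Mo87,HKL25}, and phrase it with $\ell$-adic logarithms in the manner of Chabauty and Coleman. The delicate point is the prime $2$.

\subsection{Reminder on Momose's results, and choice of a newform}

The next theorem is contained in \cite[Theorem~0.1, Proposition~2.11]{Mo87} and \cite[Theorem~1.2]{AM10}; see also \cite[Section~2]{AM22}.

\begin{theorem}[Momose, Arai--Momose]\label{tmom}
Let $N$ be composite, with $X_0^+(N)$ of positive genus. Then $X_0^+(N)(\Q)$ is trivial if $N$ is divisible by $26$, $27$ or $35$, or by a prime $p$ with $11\le p<300$ and $p\notin\{13,151,199,227,277\}$.
\end{theorem}

\begin{lemma}\label{l20}
There is no exceptional point whose level $N$ is a proper multiple of $M\in\{20,24\}$.
\end{lemma}

\begin{proof}
The curve $X_0(M)$ is elliptic, and its rational points are exactly its cusps. Let $x_1=(E,C[M])$. Then $c=x_1+x_1^\sigma$ is a cusp. The automorphism $P\mapsto c-P$ permutes the cusps and sends $x_1$ to $x_1^\sigma$. As $\Gamma_0(M)$ has no elliptic elements, this automorphism lifts to an element of the normalizer of $\Gamma_0(M)$ in $\mathrm{PSL}_2(\R)$. By the description of the normalizer in \cite[\S3]{CN79}, such an element is represented by an integral matrix of determinant dividing $M$. So there is an isogeny $E\to E^\sigma\simeq E_N$ of degree at most $M<N$, which is impossible.
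\end{proof}

By these two results we may assume that $N$ is a proper multiple of an integer $M$ of one of the following kinds:
\begin{enumerate}
\item[(A)] $M$ is $65$, $91$, or a prime $p\ge151$ with $p\ne193$;
\item[(B)] $M\in\{14,15,21,39\}$, or $M=50$ and $N=2\cdot5^c$.
\end{enumerate}
Indeed, suppose that the prime factors of $N$ lie in $\{2,3,5,7,13\}$. If $7$ or $13$ is among them, then $N$ is divisible by one of $14,21,26,35,39,65,91$. Otherwise $N$ is divisible by one of $15,20,24,27$, or divides $36$, or equals $2\cdot5^c$. The levels \eqref{genus0}, $65$ and $91$ are excluded by hypothesis.

For a newform $f=\sum a_nq^n$ of weight $2$ on $\Gamma_0(M)$, let $A_f$ be the associated quotient of $J_0(M)$. Put $\omega_f=f\,dq/q$, and let $\epsilon_Q$ be the eigenvalue of $w_Q$ on $f$.

\begin{lemma}\label{lf}
There is a newform $f$ of level $M$ with $A_f(\Q)$ finite and $\epsilon_M=-1$, and with $\epsilon_7=-1$ if $M=14$. In case \textup{(A)} we can require that $(a_2-1)/2$ is not an algebraic integer. In case \textup{(B)} we can require that $f$ has rational coefficients.
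\end{lemma}

\begin{proof}
For composite $M$ this is read from the tables \cite{LMFDB}. In case (B) any rational newform will do. In levels $65$ and $91$, take the forms with $a_2=\sqrt3$ and $a_2=\sqrt2$ respectively.

Let $M=p$, and let $\tilde J$ be the Eisenstein quotient of $J_0(p)$. By \cite{Ma77}, $w_p$ acts on $\tilde J$ as $-1$. Moreover $\tilde J(\Q)$ is generated by the image of $(0)-(\infty)$, whose order is the numerator $n$ of $(p-1)/12$.

Suppose that $\beta=(a_2-1)/2$ is integral for every newform occurring in $\tilde J$. All conjugates of $\beta$ lie in $[-1.92,0.92]$, since those of $a_2$ lie in $[-2\sqrt2,2\sqrt2]$. By Kronecker's theorem, $\beta$ is conjugate to $2\cos(2\pi/r)$ for some $r$, and necessarily $r\in\{3,4,5\}$. So $a_2\in\{\pm1,\pm\sqrt5\}$, and $(T_2^2-1)(T_2^2-5)$ annihilates $\tilde J$. As $T_2$ acts on $(0)-(\infty)$ by $3$, we get $n\mid32$. Hence $p-1$ divides $384$, which for $p\ge151$ forces $p=193$.
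\end{proof}

\subsection{An identity between Tate parameters}\label{sstate}

Let $x=(E,C)$ be exceptional of level $N$, and suppose that $j(E)$ is not integral at a prime $\gl$ of $K$ above $\ell$. Let $v$ be the valuation of $\bar\Q_\ell\supset K_\gl$ with $v(\ell)=1$. Over $\bar\Q_\ell$, each $E_d$ is a Tate curve, with parameter $q_d\in K_\gl$. Put $q=q_1$.

Up to sign, the isogeny $E\to E_N$ is induced by $z\mapsto z^a$ and its dual by $z\mapsto z^b$, where $ab=N$ and $q^a=q_N^b$. The Atkin--Lehner involution at a prime $r$ preserves exceptional points and exchanges the $r$-parts of $a$ and $b$. So we may assume that $b\mid a$, and then $M\mid a$.

The number $q_Nq^{-a/b}$ is a $b$-th root of unity. It is primitive, since otherwise there would be an isogeny $E\to E_N$ of degree less than $N$. Thus $\mu_b\subset K_\gl$. We claim that
\begin{equation}\label{esplit}
K_\gl=\Q_\ell\qquad\text{or}\qquad\ell\ge11 .
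\end{equation}
If $a\ne b$, then $j(E)$ and its conjugate $j(E_N)$ have different valuations, so $\ell$ splits in $K$. If $a=b$, then $b$ has a prime factor $r\ge5$. As $[K_\gl:\Q_\ell]\le2$, this forces $r\mid\ell^2-1$, so $\ell\ge11$.

Take $f$ as in Lemma~\ref{lf} and embed its coefficients in $\bar\Q_\ell$. In case (A) with $\ell=2$, choose the embedding so that $v(a_2-1)<1$. For $P\in X_0(M)(\bar\Q_\ell)$, let $I(P)$ be the logarithm, with respect to $\omega_f$, of the image of $(P)-(\infty)$ in $A_f$. By the Manin--Drinfeld theorem, $I$ vanishes at the cusps, and so $I(w_QP)=\epsilon_QI(P)$. On the residue disc of a smooth point, $I$ is computed by termwise integration. In particular, for the point $T(u)=(\mathbb G_m/u^\Z,\mu_M)$ with $v(u)>0$,
$$
I(T(u))=\lambda(u):=\sum_{n\ge1}\frac{a_n}nu^n .
$$
For $u\in K_\gl^\times$ with $v(u)>0$, it follows from \eqref{esplit} that
\begin{equation}\label{elog}
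v(\lambda(u)-u)>v(u),\qquad\text{unless }\ell=2\text{ and }v(u)=1.
\end{equation}
Put $x_1=(E,C[M])=T(q)$. Since $A_f(\Q)$ is finite,
\begin{equation}\label{etrace}
\lambda(q)+I(x_1^\sigma)=0 .
\end{equation}
Here $x_1^\sigma=(E_N,C')$, where $C'$ is the subgroup of order $M$ in the kernel of the dual isogeny.

We first dispose of the case $M=50$, $b=5$. Then $K_\gl=\Q_\ell$ and $\ell\equiv1\bmod5$, so $X_0(50)$ has good reduction and $\omega_f$ is integral. As $C'\cap\mu_{50}=\mu_5$, the point $x_1^\sigma$ lies in the residue disc of a cusp of width $2$, with coordinate $q_N^{1/2}$. Therefore $v(I(x_1^\sigma))\ge v(q_N)/2\ge5v(q)$. This contradicts \eqref{elog} and \eqref{etrace}.

In all other cases, let $Q$ be the largest divisor of $M$ prime to $b$. Then $M/Q$ divides $b$, so $C'$ contains $\mu_{M/Q}$. Also, the kernel of $E_{N/Q}\to E_N$ is $\mu_Q$. Hence $w_Qx_1^\sigma=T(q_{N/Q})$. The isogeny $E\to E_{N/Q}$ corresponds to the pair $(a/Q,b)$. So, as before, $q_{N/Q}=\zeta q^k$, where $\zeta\in K_\gl$ is a primitive $b$-th root of unity and $k=N/(b^2Q)$ is a positive integer. Now \eqref{etrace} becomes
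\begin{equation}\label{ekey}
\lambda(q)+\epsilon_Q\lambda(\zeta q^k)=0 .
\end{equation}

\subsection{Proof of Theorem~\ref{tint}}

It suffices to show that $k=1$ and $b\le2$. Indeed, $k=b=1$ gives $N=M$, which is excluded. If $k=1$ and $b=2$, then $4\mid N$, so $M\neq50$. Then $Q$ is the odd part of $M$, and $\epsilon_Q=-1$. So \eqref{ekey} reads $\sum_{n\text{ odd}}a_nq^n/n=0$, which is impossible because the first term dominates.

If $\ell$ is odd, then \eqref{elog} and \eqref{ekey} give $k=1$ and $\zeta\equiv\pm1\bmod\gl$. By \eqref{esplit}, the roots of unity of $K_\gl$ inject into the residue field. So $b\le2$.

Now let $\ell=2$. Then $K_\gl=\Q_2$, so $\zeta=\pm1$ and $b\le2$. We suppose that $k\ge2$ and derive a contradiction.

\paragraph{Case (A).}
By \eqref{elog} and \eqref{ekey} we have $v(\lambda(q))=kv(q)\ge2v(q)$. By \eqref{elog} again, $v(q)=1$. But then $\lambda(q)\equiv q(1+a_2q/2)\bmod4$ and $1+a_2q/2\equiv a_2-1\bmod2$. So $v(\lambda(q))<2$, a contradiction.

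\paragraph{Case (B).}
Let $\Lambda$ be the lattice of periods of $\omega_f$ on $\Gamma_1(M)$. For levels up to $200$, Stevens \cite[Theorems~2.3 and~7.1]{St89} showed that $\Lambda$ is the lattice of N\'eron periods of an elliptic curve $B/\Q$ isogenous to $A_f$, and that $\Lambda$ is contained in the lattice of N\'eron periods of every curve $\Q$-isogenous to $B$.

No non-zero point of the finite group $B(\Q)$ lies in the formal group of $B$ at $2$. Indeed, such a point would have order $2$. The corresponding isogeny $B\to B'$ would not be an isomorphism of formal groups, so it would pull back a N\'eron differential to twice a N\'eron differential. Its dual would then preserve N\'eron differentials, and the lattice of $B'$ would have index $2$ in $\Lambda$.

Put $M'=N/M$. An element of $\Gamma_0(N)$ and its conjugate by $z\mapsto M'z$ have the same class in $\Gamma_0(M)/\Gamma_1(M)$. Hence
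$$
g(z)=\int_{M'z}^z\omega_f\bmod\Lambda
$$
defines a morphism $g:X_0(N)\to B$ with $g(\infty)=0$. Since $\epsilon_M=-1$, it pulls back the N\'eron differential to $\omega_f+w_N^*\omega_f$. This form is defined over $\Q$, so $g$ is too. The form is invariant under $w_N$, which has a fixed point, so $g\circ w_N=g$. Therefore $g(x)\in B(\Q)$.

For $u\ne0$ in the open $2$-adic unit disc, let $\xi(u)\in X_0(N)$ be the isogeny $z\mapsto z^a$ between the Tate curves with parameters $u$ and $\zeta u^{a/b}$. Then $\xi(q)=x$. As $\zeta=\pm1$, the analytic map $\xi$ is given by power series with rational coefficients, and it extends to $u=0$ with value a rational cusp. The computation of Subsection~\ref{sstate} shows that $g\circ\xi$ pulls back the N\'eron differential to $d\bigl(\lambda(u)+\epsilon_Q\lambda(\zeta u^k)\bigr)$.

By Honda's theorem \cite[Theorem~9]{Ho70}, the series $\theta(u)=\exp_B\lambda(u)$ lies in $u+u^2\Z[[u]]$, where $\exp_B$ is the exponential of the formal group of a minimal model. Consequently
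$$
g(\xi(u))-g(\xi(0))=\theta(u)+_B[\epsilon_Q]\,\theta(\zeta u^k).
$$
This holds near $u=0$, and hence on the whole disc by analytic continuation. Take $u=q$. The left side is in $B(\Q)$. The right side is a point of the formal group with parameter of valuation $v(q)$, because $k\ge2$. So it is non-zero, a contradiction. \qed

\subsection{Proof of Theorem~\ref{MT}}

Prime powers are covered by \cite[Theorem~1.1]{BPR13}, the list of small primes following that theorem, and \cite{BDMTV19}. So assume that $N$ is not a prime power and that $X_0^+(N)$ has a non-trivial rational point. By Mazur and Kenku \cite{Ma78,Ke81}, the composite levels with $Y_0(N)(\Q)\ne\varnothing$ all occur in \eqref{genus0}. Our point therefore lifts to an exceptional point of level $N$, which is integral by Theorem~\ref{tint}.

By Theorems~\ref{tunit} and~\ref{tmom}, the field $K$ is imaginary, and $N$ is a product of powers of $49$, of $169$, and of primes at least $151$. At least two distinct primes occur. If $7\mid N$, then $N\ge49\cdot151>5000$. Otherwise $N>151^2>2^{14}$. Both cases contradict Theorem~\ref{tlevel}. \qed

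\medskip
Corollary~\ref{c1} follows at once. For Corollary~\ref{c2}, note that a degree listed in Corollary~\ref{c1} which is not a prime power either has a factor in common with $30$ or equals $91$. Theorem~\ref{tunit} excludes integral points in all these levels.

\begin{remark}\label{rprime}
The full conjecture for the curves $X_0^+(N)$ also asks for triviality at large prime levels $p$, and our method does not reach it. The Jacobian of $X_0^+(p)$ is expected to have no quotient of rank zero, so there is no analogue of Theorem~\ref{tint}. The curve has a single cusp, so there is no unit like $U$. Even for an integral point over an imaginary field, Theorems~\ref{tiso} and~\ref{tup} give only
$$
\frac1{10}\sqrt p-O(\log p)\le\hF(E)\le\frac\pi6\sqrt p+O(\log p),
$$
and these two bounds are compatible.
\end{remark}

\end{document}
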